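\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\sumh}{\sideset{}{^h}\sum}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title[Symmetric fourth powers of prime level]{Central values of symmetric fourth power $L$-functions of prime level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We evaluate, unconditionally and with a power saving, the twisted first moment of $L(s,\sym^4f)$ at any fixed point of the critical line. Here $f$ runs over the newforms of fixed weight, prime level $q\equiv1\pmod4$ and quadratic nebentypus, with no further averaging. We deduce non-vanishing, extreme values, and lower bounds of the conjectured order for the moments. Under the Generalized Riemann Hypothesis, a positive proportion of the central values are non-zero.
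\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

The symmetric power $L$-functions of a modular form govern the distribution of its Hecke eigenvalues. Their statistics at the edge of the critical strip are well understood \cite{CM}, but little is known about their central values once the exponent exceeds two.

For the symmetric square there is a large literature, see e.g.\ \cite{IM,Khan}. In particular, Blomer \cite{Bl} computed the first two moments for forms of prime level and real primitive nebentypus, and a mixed moment of this kind was recently studied by Liu \cite{Liu}. For the symmetric cube, Hoffstein, Jung and Lee \cite{HJL} found infinitely many non-zero central values over $\mathbb Q(\sqrt{-3})$. A first moment over $\mathbb Q$ was obtained only very recently, by Huang and S\"odergren \cite{HS}, in level one and on average over the spectral parameter or the weight. At prime level, we know of no asymptotic formula on the critical line for any power beyond the square. We prove one here for the fourth power.

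Fix an even integer $k\ge4$. Let $q\equiv1\pmod 4$ be a large prime and $\chi=(\frac{\cdot}{q})$. Let $\F$ be the set of normalized newforms of weight $k$, level $q$ and nebentypus $\chi$. It is an orthogonal basis of $S_k(q,\chi)$, and $|\F|\asymp q$. We write $\lambda_f(n)$ for the unitarily normalized Hecke eigenvalues, and $\sum^h$ for a sum over $\F$ with the weights
\begin{equation}\label{omega}
\omega_f=\frac{\Gamma(k-1)}{(4\pi)^{k-1}\langle f,f\rangle}\asymp\frac1{qL(1,\Ad f)}\ll q^{-1+\eps};
\end{equation}
for the last bound see \cite{HL}. As we recall in Section \ref{S2}, the function
\begin{equation}\label{FE}
q^s\gamma(s)L(s,\sym^4f),\qquad \gamma(s)=\Gamma_{\mathbb R}(s)\Gamma_{\mathbb C}(s+k-1)\Gamma_{\mathbb C}(s+2k-2),
\end{equation}
is entire and invariant under $s\mapsto1-s$. The recipe of \cite{CFKRS} expresses the twisted first moment through the Sato--Tate average of the Euler product, which turns out to be
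\[
Z(s;\ell)=\zeta(2s)\zeta(3s)\sigma_s(\ell),\qquad
\sigma_s(\ell):=\sum_{n_1^2n_2^2n_3^3=\ell}\frac{\mu^2(n_3)}{(n_1n_2^2n_3^3)^s}.
\]

The obstacle to proving this prediction is that the $a$-th coefficient of the $L$-function involves $\lambda_f(a^4)$. The Petersson formula leads to Kloosterman sums $S_\chi(a^4,1;cq)$ with $a$ and $c$ as large as $q$, and Weil's bound leaves an error $q^{1/2+\eps}$. Even square-root cancellation in $a$ leaves $q^\eps$, which exceeds the main term. Cancellation in the modulus is needed as well.

\begin{thm}\label{thm1}
Fix $s=\frac12+it$ with $t\in\mathbb R$. For every positive integer $\ell$ coprime to $q$,
\begin{multline}\label{main}
\sumh_{f}\chi(\ell)\lambda_f(\ell^2)L(s,\sym^4f)\\
=Z(s;\ell)+q^{1-2s}\frac{\gamma(1-s)}{\gamma(s)}Z(1-s;\ell)+O_{k,t}\big(\ell^2q^{-1/18}\big).
\end{multline}
For $t=0$ the main term is understood as a limit, and equals
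\begin{equation}\label{centre}
\zeta(\tfrac32)\Big((\log q+C_k)\sigma_{1/2}(\ell)+\partial_s\sigma_s(\ell)\big|_{s=1/2}\Big),
\end{equation}
where $C_k=2\gamma_0+3\frac{\zeta'}{\zeta}(\frac32)+\frac{\gamma'}{\gamma}(\frac12)$ and $\gamma_0$ is Euler's constant.
\end{thm}

In particular,
\[
\sumh_fL(\tfrac12,\sym^4f)=\zeta(\tfrac32)(\log q+C_k)+O(q^{-1/18}).
\]
We have not optimized the exponents. The condition $q\equiv 1\pmod4$ ensures that $\F$ contains no CM forms, so all these $L$-functions are cuspidal of degree five. The nebentypus is essential to the method. For trivial nebentypus the conductor is $q^4$ rather than $q^2$, and we prove nothing in that case.

The twist by $\ell$ gives the following unconditional consequences.

\begin{thm}\label{thm2}
Let $q\equiv1\pmod4$ be a sufficiently large prime.
\begin{enumerate}
\item[(a)] For fixed $t\in\mathbb R$, there are $\gg q^{1/2-\eps}$ forms $f\in\F$ with $L(\frac12+it,\sym^4f)\ne0$.
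\item[(b)] Some $f\in\F$ satisfies $L(\frac12,\sym^4f)\ge\exp\big(\frac1{15}\sqrt{\log q/\log\log q}\big)$.
\item[(c)] For fixed real $\kappa\ge1$, we have $\sum^h_f|L(\frac12,\sym^4f)|^\kappa\gg(\log q)^{\kappa(\kappa+1)/2}$.
\end{enumerate}
\end{thm}

The exponent in (c) is the one conjectured for a symplectic family \cite{KeS}. Under the Generalized Riemann Hypothesis (GRH), part (a) can be much strengthened at the central point.

\begin{thm}\label{thm3}
Assume GRH for $L(s,\sym^4f)$ and $L(s,\Ad f)$ for all $f\in\F$. There is $c_k>0$ such that, for $q$ large, $L(\frac12,\sym^4f)>0$ for at least $c_k|\F|$ forms $f\in\F$.
\end{thm}

The argument runs as follows. In Section \ref{S2} we expand the Euler factors in Chebyshev polynomials, so that the $L$-function becomes linear in the Hecke eigenvalues. In Section \ref{S3} the diagonal of the Petersson formula gives the main term. In Section \ref{S4} we evaluate the part of the Kloosterman sum at $q$, which is a Sali\'e sum. By reciprocity, this leaves the sums
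\begin{equation}\label{defK}
K(m;c):=S(m^2,1;c)\,e\Big(\frac{2m}c\Big)
\end{equation}
with $m$ proportional to $a^2$. Sums of this shape are familiar from work on the symmetric square. The point here is that, for odd squarefree $c$ and a unit $w$, the Fourier transform of $a\mapsto K(wa^2;c)$ is a Gauss sum times a function of the same kind (Lemma \ref{lemT}). The Gauss sum also cancels the character $\chi(c)$. After Poisson summation, the sum over $c$ is therefore a sum of ordinary Kloosterman sums of small level. Section \ref{S5} treats the zero frequency, and Section \ref{S6} bounds the other frequencies by the Kuznetsov formula. Theorems \ref{thm2} and \ref{thm3} are proved in Section \ref{S7}.

Implied constants may depend on $k$, $t$ and $\eps$, and the value of $\eps$ may change from line to line.

\section{The coefficients of the symmetric fourth power}\label{S2}

For $p\ne q$ the Satake parameters of $f\in\F$ satisfy $|\alpha_p|=|\beta_p|=1$ and $\alpha_p\beta_p=\chi(p)$. Write $\alpha_p/\beta_p=e^{2i\theta_p}$. Since $\chi^2=1$, the local factor of $L(s,\sym^4f)$ at $p$ is
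\[
L_p(s,\theta_p)=\prod_{j=-2}^2(1-e^{2ij\theta_p}p^{-s})^{-1}.
\]

We first justify \eqref{FE}. No imaginary quadratic field has discriminant dividing $q$, so $f$ is not a CM form. As $k\ge2$, its symmetric fourth power is a cuspidal automorphic representation of $\mathrm{GL}_5$ \cite{Kim,KiS}. At $q$, the form $f$ generates a unitary principal series $\pi(\mu_1,\mu_2)$, with $\mu_1$ unramified and $\mu_1\mu_2$ the local component of $\chi$. With $\xi=\mu_1/\mu_2$, the parameter of $\sym^4f$ at $q$ is $\xi^2\oplus\xi\oplus1\oplus\xi^{-1}\oplus\xi^{-2}$. Only $\xi^{\pm1}$ are ramified, so the conductor is $q^2$ and the local root number is $\xi(-1)=1$. At infinity the parameter is the sum of the trivial character and the parameters of the discrete series of weights $2k-1$ and $4k-3$. This gives the factor $\gamma(s)$ and the root number $i^{6k-4}=1$.

For $q\nmid n$ put $\rho(n)=\rho_f(n)=\chi(n)\lambda_f(n^2)$. Then $\rho$ is multiplicative and $\rho(p^\nu)=U_{2\nu}(\cos\theta_p)$, where $U_m(\cos\theta)=\sin((m+1)\theta)/\sin\theta$. Thus $\rho$ is real, $|\rho(n)|\le\tau(n^2)$, and
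\begin{equation}\label{hecke}
\rho(\ell)\rho(m)=\sum_{d\mid(\ell,m)^2}\rho(\ell m/d).
\end{equation}
We expand $L_p$ in the basis $U_m$, as Conrey and Fazzari \cite{CF} do for products of Hecke $L$-functions. The analogue of the next lemma for the cube is in \cite{HS}. The underlying identity is the classical Poincar\'e series of the covariants of a binary quartic.

\begin{lemma}\label{lemcoef}
Write $L(s,\sym^4f)=\sum_nA_f(n)n^{-s}$. For $q\nmid n$,
\[
A_f(n)=\sum_{n_1n_2^2n_3^3n_4^2n_5^3=n}\mu^2(n_3)\,\rho(n_1^2n_2^2n_3^3).
\]
\end{lemma}

\begin{proof}
Both sides are multiplicative. Let $x=p^{-s}$ and $y=e^{2i\theta_p}$, so that $\rho(p^\nu)=(y^{\nu+1}-y^{-\nu})/(y-1)$; the case $y=1$ follows by continuity. The Euler factor of the right-hand side is
\[
\frac{yF(y)-F(1/y)}{(y-1)(1-x^2)(1-x^3)},
\]
where
\[
F(y)=\frac{1+x^3y^3}{(1-xy^2)(1-x^2y^2)}=\frac{1-xy+x^2y^2}{(1-xy)(1-xy^2)}.
\]
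Over the denominator $\prod_{j=\pm1,\pm2}(1-xy^j)$, the numerator of $F(y)$ is
\begin{multline*}
N(y)=1-(y+y^{-1}+y^{-2})x+(y^2+1+y^{-1}+y^{-3})x^2\\
-(y+1+y^{-2})x^3+y^{-1}x^4 .
\end{multline*}
Hence $yN(y)-N(1/y)=(y-1)(1+x)(1-x^3)$, and the Euler factor equals $L_p(s,\theta_p)$.
\end{proof}

\section{The twisted moment and its diagonal}\label{S3}

If $\ell>q$, then \eqref{main} follows from the convexity bound $L(s,\sym^4f)\ll q^{1/2+\eps}$. So we assume $\ell<q$. For $z\in\{s,1-s\}$ put
\[
V_z(x)=\frac1{2\pi i}\int_{(2)}\frac{\gamma(z+u)}{\gamma(z)}\Omega(u)x^{-u}\frac{du}u,
\]
where
\[
\Omega(u)=e^{u^2}\Big(1-\frac{u^2}{s^2}\Big)\Big(1-\frac{u^2}{(1-s)^2}\Big).
\]
Then $x^jV_z^{(j)}(x)\ll_{j,B}(1+x)^{-B}$. Giving $\Omega$ zeros is a standard way to suppress polar terms; here $\Omega(1-z)=0$ yields
\begin{equation}\label{vanish}
\int_0^\infty x^{-z}V_z(x)\,dx=0.
\end{equation}
The approximate functional equation \cite[Theorem 5.3]{IK} reads
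\[
L(s,\sym^4f)=\sum_{z=s,\,1-s}\frac{q^z\gamma(z)}{q^s\gamma(s)}\sum_{n\ge1}\frac{A_f(n)}{n^z}V_z\Big(\frac nq\Big),
\]
with two terms also when $t=0$. The outer factors have modulus one. Since $|A_f(n)|\le\tau_5(n)$, the terms with $q\mid n$ contribute $O(q^{-1/2+\eps})$.

For $q\nmid n$, the Petersson formula \cite[Proposition 14.5]{IK} gives $\sum^h_f\rho(n)=\delta_{n=1}+\Delta(n)$, where
\begin{equation}\label{pet}
\Delta(n)=2\pi i^{-k}\chi(n)\sum_{c\ge1}\frac{S_\chi(n^2,1;cq)}{cq}J_{k-1}\Big(\frac{4\pi n}{cq}\Big).
\end{equation}
As $\chi$ has prime conductor, Weil's bound $|S_\chi(m,1;cq)|\le\tau(cq)\sqrt{cq}$ holds. Also $J_{k-1}(y)\ll \mathfrak m(y):=\min(y^3,y^{-1/2})$, and so
\begin{equation}\label{bessum}
\sum_{c\ge1}\frac{\tau(c)}{\sqrt c}\,|J_{k-1}(4\pi y/c)|\ll y^{1/2}(1+y)^\eps\qquad(y>0).
\end{equation}
In particular,
\begin{equation}\label{weil}
\Delta(n)\ll n^{1/2+\eps}q^{-1}.
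\end{equation}

We insert Lemma \ref{lemcoef} and put $m=n_1^2n_2^2n_3^3$. By \eqref{hecke},
\begin{equation}\label{split}
\sumh_f\rho(\ell)\rho(m)=\delta_{\ell=m}+\sum_{d\mid(\ell,m)^2}\Delta(\ell m/d).
\end{equation}
In the contribution of $\delta_{\ell=m}$, the condition $q\nmid n_4n_5$ can be dropped at negligible cost. With $\Xi(w)=q^w\gamma(w)Z(w;\ell)$, this contribution is
\[
\frac1{q^s\gamma(s)}\cdot\frac1{2\pi i}\int_{(2)}\big(\Xi(s+u)+\Xi(1-s+u)\big)\Omega(u)\frac{du}u .
\]
Move the contour to $\Re u=-\frac17$, where the expression is $O(q^{-1/7+\eps})$. If $t\neq0$, the residues at $u=\pm it$ cancel because $\Omega(u)/u$ is odd, and the residue at $u=0$ is the main term of \eqref{main}. If $t=0$, the double pole at $u=0$ gives \eqref{centre}.

The remaining terms are controlled by the following estimate, which is proved in Sections \ref{S4}--\ref{S6}.

\begin{prop}\label{prop}
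Let $z\in\{s,1-s\}$ and $0<X\le q$. Let $r\le q^4$ be a positive integer coprime to $q$, and put $Q=1+rX/q$. Then
\[
\sum_{q\nmid a}\frac{\Delta(ra^2)}{a^z}V_z\Big(\frac aX\Big)\ll Q^{3/2}q^{-9/160+\eps}.
\]
\end{prop}

To deduce Theorem \ref{thm1}, fix $n_2,\dots,n_5$ and $d\mid\ell^2$, and let $M=n_2^2n_3^3n_4^2n_5^3$. We may assume $M\le q^{1+\eps}$. The condition $d\mid m^2$ in \eqref{split} is equivalent to $d_1\mid n_1$, for a certain divisor $d_1$ of $(d,\ell)$. Writing $n_1=d_1a$, we obtain $(Md_1)^{-z}$ times the sum in Proposition \ref{prop}, with
\[
r=\ell d_1^2n_2^2n_3^3/d\le\ell^2M,\qquad X=q/(Md_1),\qquad rX/q\le\ell .
\]
The sum of $M^{-1/2}$ over $n_2,\dots,n_5$ and $d$ is $O(q^\eps)$. The total is therefore $O(\ell^{3/2}q^{-9/160+\eps})$. Since $\frac9{160}>\frac1{18}$, Theorem \ref{thm1} follows.

\section{The Sali\'e part}\label{S4}

By \eqref{bessum}, the terms of \eqref{pet} with $q\mid c$ contribute $O(n^{1/2+\eps}q^{-2})$. For $q\nmid c$, twisted multiplicativity and Sali\'e's formula \cite[\S12.3]{IK} give
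\[
S_\chi(n^2,1;cq)=\chi(c)\sqrt q\;S(n^2\bar q^2,1;c)\sum_\pm e\Big(\mp\frac{2n\bar c}q\Big).
\]
We apply the reciprocity law $\bar c/q+\bar q/c\equiv1/(cq)\pmod1$ and find
\[
\Delta(n)=2\pi i^{-k}\chi(n)\sum_\pm\Delta_\pm(n)+O(n^{1/2+\eps}q^{-2}),
\]
where, with $K$ as in \eqref{defK},
\[
\Delta_\pm(n)=\frac1{\sqrt q}\sum_{c\ge1}\frac{\chi(c)}cK(\pm n\bar q;c)\,\Phi\Big(\frac n{cq}\Big),\qquad\Phi(y)=J_{k-1}(4\pi y)e(\mp2y).
\]
We fix the sign from now on, and note that
\begin{equation}\label{Phi}
y^j\Phi^{(j)}(y)\ll_j(1+y)^j\,\mathfrak m(y).
\end{equation}

For $n=ra^2$, the factor $\chi(n)=\chi(r)$ does not depend on $a$. The function $\Delta_\pm$ is defined for all $n\ge1$ and satisfies \eqref{weil}. Discarding the error term above and restoring the terms with $q\mid a$ therefore costs
\[
\ll r^{1/2}X^{3/2}q^{-2+\eps}\ll Q^{1/2}q^{-1/2+\eps}.
\]
It remains to bound $\sum_{a\ge1}\Delta_\pm(ra^2)a^{-z}V_z(a/X)$.

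Let $\eta\ge0$ be smooth and supported in $[\frac12,2]$, with $\sum_{j\ge0}\eta(x/2^j)=1$ for $x\ge1$. We insert this partition of unity in $a$. The pieces $\eta(a/A)$ with $A=2^j>Xq^\eps$ are negligible. To each of the others we apply Poisson summation modulo $c$, which gives
\begin{equation}\label{poisson}
\frac1{\sqrt q}\sum_{c\ge1}\frac{\chi(c)}{c^2}\sum_{h\in\mathbb Z}T_{\pm r\bar q}(h;c)\,I(h,c),
\end{equation}
where
\begin{align*}
T_w(h;c)&=\sum_{a\bmod c}K(wa^2;c)\,e\Big(\frac{ha}c\Big),\\
I(h,c)&=\int_0^\infty\eta\Big(\frac aA\Big)a^{-z}V_z\Big(\frac aX\Big)\Phi\Big(\frac{ra^2}{cq}\Big)e\Big(-\frac{ha}c\Big)da .
\end{align*}
Weil's bound and the Chinese remainder theorem give
\begin{align}
|T_w(h;c)|&\le\tau(c)c^{3/2},\label{Ttriv}\\
T_w(h;c_1c_2)&=T_{w\bar c_2}(h\bar c_2;c_1)\,T_{w\bar c_1}(h\bar c_1;c_2)\qquad\text{if }(c_1,c_2)=1.\label{Tmult}
\end{align}
For $(2w,c)=1$, let $G(w;c)=\sum_{a\bmod c}e(wa^2/c)=(\frac wc)\epsilon_c\sqrt c$, where $\epsilon_c=1$ or $i$ according as $c\equiv1$ or $3\pmod4$. The next lemma is the arithmetic heart of the paper. We postpone its proof to Section \ref{S61}.

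\begin{lemma}\label{lemT}
Let $(2w,c)=1$. If $c$ is squarefree, then
\begin{equation}\label{selfdual}
T_w(h;c)=G(-w;c)\,K(-\overline{64w}\,h^2;c).
\end{equation}
If $c=p^\nu$ with $\nu\ge2$, then $T_w(0;c)=G(-w;c)\varphi(c)$, and $|T_w(h;c)|=c$ whenever $p\nmid h$.
\end{lemma}

\section{The contribution from the zero frequency}\label{S5}

The terms of \eqref{poisson} with $h=0$ involve the function
\[
\Theta(y)=\sum_{c\ge1}\frac{\chi(c)}{c^2}T_{\pm r\bar q}(0;c)\,\Phi\Big(\frac yc\Big).
\]

\begin{lemma}\label{lemzero}
There is a number $\Theta_0\ll q^\eps$, independent of $y$, such that $\Theta(y)=\Theta_0+O(q^\eps(1+y)^{-1/7})$ for all $y>0$.
\end{lemma}

\begin{proof}
Write $c=gb^2$, where $b^2$ is the product of the prime powers $p^\nu\|c$ with $p\nmid2r$ and $\nu$ even. The sum $T_w(0;g)$ is unchanged when $w$ is multiplied by the square of a unit. So \eqref{Tmult} and Lemma \ref{lemT} give
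\begin{equation}\label{Thetasplit}
\Theta(y)=\sum_g\frac{\chi(g)T_{\pm r\bar q}(0;g)}{g^2}\sum_{(b,2rqg)=1}\frac{\varphi(b)}{b^2}\Phi\Big(\frac y{gb^2}\Big).
\end{equation}
Here every prime $p\nmid2r$ that divides $g$ does so to an odd power.

From $\varphi(b)/b=\sum_{d\mid b}\mu(d)/d$ we get
\[
\sum_{b\le x,\ (b,n)=1}\frac{\varphi(b)}b=\delta_nx+O(\tau(n)\log2x)\qquad(x\ge1),
\]
with $0\le\delta_n\le1$. We claim that
\begin{equation}\label{bsum}
\sum_{(b,n)=1}\frac{\varphi(b)}{b^2}\Phi\Big(\frac y{b^2}\Big)=\delta_n\int_0^\infty\Phi\Big(\frac y{x^2}\Big)\frac{dx}x+O\big(\tau(n)(1+y)^{-1/7}\big).
\end{equation}
The integral converges absolutely and is independent of $y$. For $y\le1$, the sum and the integral are both $O(1)$. For $y>1$, the ranges $b,x\le y^{1/3}$ contribute $O(y^{-1/6})$ by \eqref{Phi}. In the remaining range we sum by parts. The derivative of $x^{-1}\Phi(y/x^2)$ is $O(x^{-2}+\sqrt y\,x^{-3})$, so the error is $O(\tau(n)y^{-1/6}\log2y)$. This proves \eqref{bsum}.

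After inserting \eqref{bsum} in \eqref{Thetasplit}, it suffices to show that
\[
\sum_{q\nmid g}\tau(g)\,|T_{\pm r\bar q}(0;g)|\,g^{-13/7}\ll q^\eps .
\]
We majorize this sum by an Euler product. For $p\mid2r$ the factor is $O(1)$, by \eqref{Ttriv}. For $p\nmid2w$, Lemma \ref{lemT} gives $|T_w(0;p)|=\sqrt p$ and $|T_w(0;p^\nu)|\le p^{3\nu/2}$. Only odd $\nu$ occur, so the factor at $p\nmid 2r$ is $1+O(p^{-15/14})$.
\end{proof}

We sum the terms with $h=0$ over $A\le Xq^\eps$. The resulting weight $\sum_A\eta(a/A)$ lies in $[0,1]$ and equals $1$ for $1\le a\le Xq^\eps/2$. Since $\Theta\ll q^\eps$, the total is
\[
\frac1{\sqrt q}\int_0^\infty a^{-z}V_z\Big(\frac aX\Big)\Theta\Big(\frac{ra^2}q\Big)da+O(q^{-1/2+\eps}).
\]
The constant $\Theta_0$ contributes nothing, by \eqref{vanish}. The rest of the integral term is
\[
\ll q^{-1/2+1/7+\eps}X^{1/2-2/7}\ll q^{-1/7+\eps},
\]
which is acceptable for Proposition \ref{prop}.

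\section{The contribution from the non-zero frequencies}\label{S6}

We need a bound for sums of Kloosterman sums against a periodic function. It comes from the theory of Deshouillers and Iwaniec \cite{DI}, with Dirichlet characters as in \cite{BM,Dr}. We quote the ingredients from Topacogullari \cite{To}. Let $\vartheta=7/64$ be the Kim--Sarnak exponent \cite{Kim}.

\begin{lemma}\label{lemKuz}
Let $m,R,D$ be positive integers with $(R,D)=1$, and let $F$ be a function on $(\mathbb Z/R\mathbb Z)^\times$ with $|F|\le1$. Let $\phi$ be smooth and supported on $x\asymp x_0$, with $\phi^{(j)}\ll(P/x_0)^j$ for $j=0,1,2$, where $P\ge1+x_0$. Then
\begin{multline*}
\sum_{\substack{D\mid c\\(c,R)=1}}F(c)\frac{S(m,\bar R^2;c)}c\,\phi\Big(\frac{4\pi\sqrt m}{Rc}\Big)\\
\ll R^{3/2}m^\vartheta P^2\Big(\frac P{x_0}\Big)^{2\vartheta}\big(mRDP(1+x_0^{-1})\big)^\eps .
\end{multline*}
\end{lemma}

\begin{proof}
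We suppress $\eps$-powers. Expand $F$ in Dirichlet characters modulo $R$. By Parseval's identity, the coefficients have $\ell^1$-norm at most $R^{1/2}$. For a single character, the sum is $R$ times the geometric side of the Kuznetsov formula for $\Gamma_0(R^2D)$, up to a factor of modulus one. The nebentypus has modulus $R$, the cusps are $\infty$ and $1/D$, and the frequencies are $m$ and $1$; see \cite[\S2.2 and Theorem 2.3]{To}.

By \cite[Lemmas 2.7 and 2.8]{To}, the squares of the normalized Fourier coefficients, summed over the spectrum up to height $T\ge1$, are $\ll T^2m^{2\vartheta}$ at the first cusp and $\ll T^2$ at the second. This covers the Maass, holomorphic and Eisenstein parts, for characters of either parity.

By \cite[Lemma 2.4]{To}, the correspondingly normalized Bessel transforms of $\phi$ are $\ll(P/x_0)^{2\vartheta}$ on the exceptional spectrum and $\ll1$ elsewhere. At height $T\gg1+x_0$ they are also $\ll P^2(T^{-5/2}+x_0T^{-3})$. By Cauchy's inequality, the heights $T\ll P$ contribute $\ll m^\vartheta P^2(P/x_0)^{2\vartheta}$. A dyadic range $T\gg P$ contributes $\ll m^\vartheta P^2(T^{-1/2}+P/T)$. Summing over $T$ proves the lemma.
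\end{proof}

In the terms of \eqref{poisson} with $h\ne0$, we insert the partition $\eta(c/C)$ and call the resulting pieces $\mathcal N(A,C)$. We write $\lesssim$ for $\ll$ up to a factor $(qC)^\eps$. Put
\[
Y=\frac{rA^2}{qC},\qquad H=\frac CA(1+Y),\qquad P=\frac{(1+Y)^2}Y .
\]
Since $rA/q\lesssim Q$, we have $H\lesssim Q(1+1/Y)$. By \eqref{Phi} and integration by parts,
\[
I(h,c)\ll_jA^{1/2}\,\mathfrak m(Y)(H/|h|)^j.
\]
So we may restrict to $0<|h|\lesssim H$, with an error $O((qC)^{-10})$. In this range
\begin{equation}\label{Ider}
(c\,\partial_c)^jI(h,c)\lesssim A^{1/2}\,\mathfrak m(Y)(1+Y)^j\qquad(j=0,1,2).
\end{equation}

We now write the modulus as $gc$, where $c$ is the product of the primes $p\nmid2r$ that divide it exactly once. Thus $c$ is squarefree and coprime to $R:=64rg$, and every prime factor $p\nmid2r$ of $g$ satisfies $p^2\mid g$. By \eqref{Tmult}, the complete sum splits into a factor modulo $g$ and a factor modulo $c$.

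The factor modulo $g$ depends on $c$ only through $c\bmod g$. By \eqref{Ttriv} and Lemma \ref{lemT}, it is $\lesssim g^2v_h(g)$, where
\[
v_h(g)=\prod_{p^\nu\|g,\ p\mid2rh}p^{-\nu/2}\prod_{p^\nu\|g,\ p\nmid2rh}p^{-\nu}.
\]
In the second product $\nu\ge2$. Hence
\begin{equation}\label{gsum}
\sum_gv_h(g)g^{2/5}\ll\prod_{p\mid2rh}O(1)\prod_p\big(1+O(p^{-6/5})\big)\lesssim1 .
\end{equation}

The factor modulo $c$ is given by \eqref{selfdual}. Since $\chi(c)(\frac qc)=1$ by quadratic reciprocity, we obtain
\begin{multline*}
\chi(c)\,T_{\pm r\overline{qg}}(h\bar g;c)=\epsilon_c\Big(\frac{\mp rg}c\Big)\sqrt c\;K(\mp qh^2\bar R;c)\\
=\epsilon_c\Big(\frac{\mp rg}c\Big)e\Big(\pm\frac{2qh^2\bar c}R\Big)\sqrt c\;S(q^2h^4,\bar R^2;c)\,e\Big(\mp\frac{2qh^2}{Rc}\Big).
\end{multline*}
The first three factors in the last line depend only on $c\bmod R$. In particular, no character of conductor $q$ remains.

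We remove the conditions that $c$ be squarefree and prime to $q$ by inclusion--exclusion. This introduces a condition $D\mid c$, where $D$ has the form $b^2$ or $qb^2$ and is coprime to $R$. We arrive at
\begin{equation}\label{NAC}
\mathcal N(A,C)\lesssim\Big(\frac Aq\Big)^{1/2}\mathfrak m(Y)\sum_{0<|h|\lesssim H}\sum_gv_h(g)\sum_D|\mathcal S|+(qC)^{-10},
\end{equation}
with
\[
\mathcal S=\Big(\frac gC\Big)^{1/2}\sum_{\substack{D\mid c\\(c,R)=1}}F(c)\frac{S(q^2h^4,\bar R^2;c)}c\,\phi\Big(\frac{4\pi qh^2}{Rc}\Big).
\]
Here $F$ has period $R$ and $|F|\le1$, while $\phi$ is defined by
\[
\phi\Big(\frac{4\pi qh^2}{Rc}\Big)=\Big(\frac C{gc}\Big)^{1/2}\eta\Big(\frac{gc}C\Big)\frac{I(h,gc)}{A^{1/2}\,\mathfrak m(Y)}\,e\Big(\mp\frac{2qh^2}{Rc}\Big).
\]
It is supported on
\[
x\asymp x_0:=\frac{qh^2}{rC}=P\Big(\frac hH\Big)^2\lesssim P,
\]
and \eqref{Ider} shows that $\phi^{(j)}\lesssim(P/x_0)^j$ for $j\le2$.

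We bound $\mathcal S$ in two ways. Weil's bound gives $\mathcal S\lesssim1/D$. Lemma \ref{lemKuz}, with $P$ enlarged by a factor $(qC)^\eps$, gives
\[
\mathcal S\lesssim g^2r^{3/2}C^{-1/2}q^{2\vartheta}H^{4\vartheta}P^2 .
\]
Now $r^{3/2}C^{-1/2}=r(qY)^{1/2}/A\lesssim Q(q/A)^2(Y/q)^{1/2}$, and $\frac12-2\vartheta=\frac9{32}$. So the second bound implies
\[
\mathcal S\lesssim g^2\Big(\frac qA\Big)^2Q^{3/2}q^{-9/32}\max(Y^{5/2},Y^{-2}).
\]
Taking the geometric mean of the two bounds, with weights $\frac45$ and $\frac15$, we find
\[
\mathcal S\lesssim D^{-4/5}g^{2/5}\Big(\frac qA\Big)^{2/5}Q^{3/10}q^{-9/160}\max(Y^{1/2},Y^{-2/5}).
\]
We insert this in \eqref{NAC}. The sum over $D$ converges, the sum over $g$ is \eqref{gsum}, and there are $\lesssim Q(1+1/Y)$ values of $h$. Therefore
\[
\mathcal N(A,C)\lesssim\Big(\frac Aq\Big)^{1/10}Q^{13/10}q^{-9/160}\min(1,Y)+(qC)^{-10}.
\]
Since $A\le q^{1+\eps}$ and $Y\le q^6/C$, the sum over dyadic $A$ and $C$ is $O(Q^{3/2}q^{-9/160+\eps})$. Together with Sections \ref{S4} and \ref{S5}, this proves Proposition \ref{prop}.

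\subsection{Proof of Lemma \ref{lemT}}\label{S61}
Let first $c=p$ be prime. For every $m$ we have
\begin{equation}\label{Kp}
K(m;p)=\sum_{y\bmod p}\Big(\frac{y(y-4)}p\Big)e\Big(\frac{my}p\Big).
\end{equation}
Indeed, both sides equal $-1$ if $p\mid m$. Otherwise $K(m;p)=\sum_{x\ne0}e(m(x+\bar x+2)/p)$, and the equation $x+\bar x+2=y$ has $1+(\frac{y(y-4)}p)$ solutions.

We put $m=wa^2$ in \eqref{Kp} and evaluate the Gauss sum over $a$. This gives
\[
T_w(h;p)=G(w;p)\sum_{y\ne0}\Big(\frac{y-4}p\Big)e\Big(-\frac{\overline{4wy}\,h^2}p\Big).
\]
Substitute $y=16\bar u$. Then $(\frac{y-4}p)=(\frac{-1}p)(\frac{u(u-4)}p)$, and the exponential becomes $e(-\overline{64w}\,h^2u/p)$. A second application of \eqref{Kp} proves \eqref{selfdual} for primes.

Both $G$ and $K$ satisfy $G(w;c_1c_2)=G(w\bar c_2;c_1)G(w\bar c_1;c_2)$ for coprime $c_1,c_2$. Since $\overline{64w\bar c_2}\,(h\bar c_2)^2\equiv\overline{64w}\,h^2\bar c_2\pmod{c_1}$, the squarefree case follows from \eqref{Tmult}.

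Now let $c=p^\nu$ with $\nu\ge2$. The classical evaluation of Kloosterman sums to odd prime power moduli \cite[\S12.3]{IK} shows that $K(m;c)=0$ if $p\mid m$, and that $K(m;c)=G(m;c)e(4m/c)+G(-m;c)$ otherwise. Hence
\[
T_w(h;c)=G(w;c)\sum_{\substack{a\bmod c\\p\nmid a}}e\Big(\frac{4wa^2+ha}c\Big)+G(-w;c)\sum_{\substack{a\bmod c\\p\nmid a}}e\Big(\frac{ha}c\Big).
\]
Shifting $a$ by multiples of $p^{\nu-1}$ shows that only the class $8wa+h\equiv0\pmod p$ contributes to the first sum. If $h=0$, that sum therefore vanishes, and the second is $\varphi(c)$. If $p\nmid h$, the first is a complete Gauss sum of absolute value $\sqrt c$, and the second vanishes. \qed

\section{Non-vanishing and large values}\label{S7}

Write $\mathcal L_f=L(\frac12,\sym^4f)$, which is real. By a \emph{polynomial} we mean a finite sum $W=\sum_{q\nmid n}w_n\rho(n)$. Put $\|W\|=\sum|w_n|\tau(n^2)n^2$. The relation \eqref{hecke} also holds with $\tau(n^2)$ in place of $\rho(n)$, so this norm is submultiplicative.

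We may regard $W$ as a function of independent random angles $\theta_p$ with the Sato--Tate law. Its expectation is then $\E W=w_1$, and \eqref{weil} gives
\begin{equation}\label{model0}
\sumh_fW=\E W+O(\|W\|q^{-1}).
\end{equation}
For real $s>0$, let $\E_s$ be the expectation obtained by multiplying the law of each $\theta_p$ by the positive density $L_p(s,\theta_p)/\E L_p(s,\cdot)$. Lemma \ref{lemcoef} and the orthonormality of the $U_m$ give $\E_s\rho(\ell)=\sigma_s(\ell)$. So Theorem \ref{thm1} yields
\begin{equation}\label{model1}
\sumh_f\mathcal L_fW=\zeta(\tfrac32)\big((\log q+C_k)\E_{1/2}W+\partial_s\E_sW|_{s=1/2}\big)+O(\|W\|q^{-1/18}).
\end{equation}

\subsection{Proof of Theorem \ref{thm2}(a) and (b)}
Let $\mathcal M(\ell)$ denote the left-hand side of \eqref{main}. If $t=0$, then $\mathcal M(1)\gg1$. If $t\ne0$, choose $p\in\{2,3\}$ with $p^{6it}\ne1$. Since $\sigma_s(p^3)=p^{-3s}$,
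\[
\mathcal M(p^3)-p^{3s-3}\mathcal M(1)=\zeta(2s)\zeta(3s)(p^{-3s}-p^{3s-3})+o(1),
\]
and the constant on the right is non-zero. In both cases $\sum^h_f|L(s,\sym^4f)|\gg1$. Part (a) follows from \eqref{omega} and the convexity bound.

For (b) we use Soundararajan's resonance method. Let $N=q^{1/200}$. By \cite[Theorem 2.1]{So}, there are $x_n\ge0$, for $n\le N$, with $\sum x_n^2=1$ and
\[
\sum_{mj\le N}\frac{x_mx_{mj}}{\sqrt j}\ge\exp\Big((1+o(1))\sqrt{\log N/\log\log N}\Big).
\]
Take $W=(\sum x_n\rho(n^2))^2\ge0$. Then $\|W\|\ll N^{10}=q^{1/20}$, and $\sum^h_fW=1+o(1)$ by \eqref{model0}. By \eqref{hecke}, the coefficients $w_\ell$ are non-negative and supported on $\ell\le N^4$, and $w_{j^2}\ge\sum_mx_mx_{mj}$. For $\ell\le N^4$ and $q$ large, the quantity \eqref{centre} is non-negative, and it is at least $j^{-1/2}$ when $\ell=j^2$. Hence $\sum^h_f\mathcal L_fW$ is at least the double sum above, up to $o(1)$. As $\sqrt{200}<15$, part (b) follows.

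\subsection{Truncated Euler products}
The remaining proofs adapt the methods of Heap and Soundararajan \cite{HeS} and of Harper \cite{Ha}. The latter is used with a mollifier, as in \cite{LR,DFL}.

For $j\ge1$ put $y_j=\exp(e^j)$ and $N_j=e^{-j}\log q$, and let $y_0=1$. Let $N_*$ be a large constant, and let $J$ be the largest index with $N_J\ge N_*$. For $1\le j\le J$ define
\[
A_j=\sum_{y_{j-1}<p\le y_j}\frac{\rho(p^2)}{\sqrt p},\qquad\nu_j=2\lceil N_j^{4/5}\rceil,\qquad E_j(x)=\sum_{n=0}^{\nu_j}\frac{x^n}{n!}.
\]
As $\nu_j$ is even, for real $x$ we have
\begin{equation}\label{trunc}
0<E_j(x)\le e^{|x|},\qquad|E_j(x)-e^x|\le e^{3|x|-\nu_j}.
\end{equation}
In particular, for $N_*$ large,
\begin{equation}\label{trunc2}
E_j(x)=e^x\big(1+O(e^{-\nu_j/2})\big)\qquad\text{if }x\ll N_j^{3/4}.
\end{equation}

We use two facts repeatedly. First, $\sum_{y_{j-1}<p\le y_j}1/p\ll1$. So, by Hoeffding's inequality, a sum over this range of independent variables of size $O(p^{-1/2})$ and mean $O(1/p)$ is sub-Gaussian, uniformly in $j$. Second, suppose that $\|W_j\|\le y_j^{O(\nu_j)}$ for each $j$. Then $\|\prod_jW_j\|\le q^{O(N_*^{-1/5})}$, which is at most $q^{1/100}$ for $N_*$ large.

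\begin{lemma}\label{lemM}
Fix $\alpha\in\mathbb R$ and put $M_\alpha=\prod_{j\le J}E_j(\alpha A_j)$. If $N_*$ is fixed and sufficiently large, then
\[
\sumh_f\mathcal L_fM_\alpha\gg(\log q)^{1+\alpha+\alpha^2/2}.
\]
\end{lemma}

\begin{proof}
We have $\E_{1/2}\rho(p^2)=p^{-1/2}+p^{-1}$ and $\E_{1/2}\rho(p^2)^2=1+O(p^{-1/2})$. Hence
\[
\E_{1/2}\exp\Big(\frac{\alpha\rho(p^2)}{\sqrt p}\Big)=1+\frac{\alpha+\alpha^2/2}p+O(p^{-3/2}).
\]
By \eqref{trunc}, $\E_{1/2}E_j(\alpha A_j)=(1+O(e^{-\nu_j}))\E_{1/2}e^{\alpha A_j}\asymp1$. Therefore $\E_{1/2}M_\alpha\asymp(\log y_J)^{\alpha+\alpha^2/2}$.

Let $S_j$ be the logarithmic derivative, at $s=\frac12$, of the density attached to the primes in $(y_{j-1},y_j]$. Under $\E_{1/2}$ it is a sum of independent variables of mean zero and size $O(p^{-1/2}\log p)$, so $\E_{1/2}S_j^2\ll e^{2j}$. By Cauchy's inequality,
\[
\partial_s\E_sE_j(\alpha A_j)|_{s=1/2}=\E_{1/2}\big(E_j(\alpha A_j)S_j\big)\ll e^j .
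\]
Thus the logarithmic derivative of $\E_sM_\alpha$ at $s=\frac12$ is $\ll e^J\le(\log q)/N_*$, with an implied constant independent of $N_*$. For $N_*$ large, the first term of \eqref{model1} dominates.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}(c)}
The case $\kappa=1$ follows from Theorem \ref{thm1}. Let $\kappa>1$, $\alpha=\kappa-1$ and $\kappa'=\kappa/\alpha$. Distinguishing whether or not $|A_j|\le N_j^{3/4}$, and using \eqref{trunc2}, we find
\[
E_j(\alpha A_j)^{\kappa'}\le\big(1+O(e^{-\nu_j/2})\big)E_j(\kappa A_j)+\big(1+E_j(\alpha A_j)^{\lceil\kappa'\rceil}\big)A_j^2N_j^{-3/2}.
\]
The right-hand side is a polynomial with expectation $(1+O(N_j^{-3/2}))\E e^{\kappa A_j}$. By independence and \eqref{model0},
\[
\sumh_fM_\alpha^{\kappa'}\ll\prod_{j\le J}\E e^{\kappa A_j}\ll(\log q)^{\kappa^2/2}.
\]
On the other hand, $\sum^h_f\mathcal L_fM_\alpha\gg(\log q)^{(\kappa^2+1)/2}$ by Lemma \ref{lemM}. H\"older's inequality now gives (c), since $\kappa(\kappa^2+1)-(\kappa-1)\kappa^2=\kappa(\kappa+1)$.

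\subsection{Proof of Theorem \ref{thm3}}
We first show that, under GRH,
\begin{equation}\label{second}
\sumh_f(\mathcal L_fM_{-1})^2\ll\log q .
\end{equation}
Put $\psi_i(n)=n^{-1/\log y_i}\max(0,1-\log n/\log y_i)$. Chandee's inequality \cite[Theorem 2.1]{Ch}, with $x=y_i$ and $\lambda=1$, states that for $1\le i\le J$,
\[
\log|\mathcal L_f|\le\sum_{p^\nu\le y_i}\frac{\psi_i(p^\nu)}{\nu p^{\nu/2}}\big(1+2\cos2\nu\theta_p+2\cos4\nu\theta_p\big)+O(N_i).
\]
The terms with $\nu\ge3$ contribute $O(1)$. Expressing the others through $\rho$, we obtain
\begin{equation}\label{chandee}
\log|\mathcal L_f|\le\sum_{j\le i}B_{j,i}+\tfrac12\log\log q+O(N_i),
\end{equation}
where
\[
B_{j,i}=\sum_{y_{j-1}<p\le y_j}\Big(\psi_i(p)\frac{\rho(p^2)}{\sqrt p}+\psi_i(p^2)\frac{\rho(p^4)-\rho(p^3)+\rho(p^2)-\rho(p)}{2p}\Big).
\]

Let $\mathcal W_j$ consist of $A_j$ and the $B_{j,i}$ with $j\le i\le J$. Call $j$ \emph{good} for $f$ if $|W|\le N_j^{3/4}$ for all $W\in\mathcal W_j$. Put $\Pi_{J+1}=1$ and, for $j\le J$,
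\[
\Pi_j=\sum_{W\in\mathcal W_j}\big(W/N_j^{3/4}\big)^{2m_j},\qquad m_j=\lfloor\delta N_j\rfloor .
\]
Here $\delta>0$ is an absolute constant, so small that $\|\Pi_j\|\le q^{1/4}$. If $j$ is not good, then $\Pi_j\ge1$.

For a given $f$, let $i\le J$ be maximal such that $1,\dots,i$ are all good. By \eqref{chandee} and \eqref{trunc2}, we have $(\mathcal L_fM_{-1})^2\ll e^{O(N_i)}P_i\log q$, where
\[
P_i=\Pi_{i+1}\prod_{j\le i}E_j(2B_{j,i}-2A_j)\prod_{i<j\le J}E_j(-A_j)^2 .
\]
Each $P_i$ is non-negative on all of $\F$, and $\|P_i\|\le q^{1/2}$. Choose a constant $i_0$ such that the factor $e^{O(N_i)}$ is at most $q^{1/4}$ for $i\ge i_0$. For $q$ large, every $j\le i_0$ is good for every $f$, because the sums involved are bounded. So \eqref{model0} gives
\begin{equation}\label{sumi}
\sumh_f(\mathcal L_fM_{-1})^2\ll1+\log q\sum_{i_0\le i\le J}e^{O(N_i)}\,\E P_i .
\end{equation}

The expectation $\E P_i$ factors over $j$. The term of $B_{j,i}-A_j$ indexed by $p$ has mean zero and size $O(e^{-i}p^{-1/2}\log p+p^{-1})$. The squares of these sizes, summed over $p\le y_i$, are $O(1)$. By \eqref{trunc} and Hoeffding's inequality, the factors with $j\le i$ therefore have product $O(1)$. In particular, $\E P_J\ll1$.

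Now let $i<J$. The factors with $j>i+1$ contribute $e^{O(J-i)}\ll N_i^{O(1)}$. For $W\in\mathcal W_{i+1}$ we have the sub-Gaussian bound $\E W^{4m}\le(O(m))^{2m}$. So Cauchy's inequality bounds the factor with $j=i+1$ by
\[
\ll(J-i+1)\big(O(m_{i+1}N_{i+1}^{-3/2})\big)^{m_{i+1}}.
\]
Hence $\E P_i\ll\exp(-cN_i\log N_i)$ for some $c>0$. The $N_i$ form a geometric progression, so the sum in \eqref{sumi} is bounded. This proves \eqref{second}.

Let $\F^+=\{f\in\F:\mathcal L_f>0\}$. Since $M_{-1}>0$, Lemma \ref{lemM} gives
\[
\sum_{f\in\F^+}\omega_f\mathcal L_fM_{-1}\gg\sqrt{\log q}.
\]
By \eqref{second} and Cauchy's inequality, $\sum_{f\in\F^+}\omega_f\gg1$.

It remains to remove the weights. For $p\ne q$, the Euler factor of $1/L(s,\Ad f)=\sum\mu_f(n)n^{-s}$ is $1-\rho(p)p^{-s}+\rho(p)p^{-2s}-p^{-3s}$. Under GRH we have $1/L(s,\Ad f)\ll(q|s|)^\eps$ for $\Re s\ge\frac34$. A contour shift therefore gives, with $x=q^{1/10}$,
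\[
\frac1{L(1,\Ad f)}=\sum_{n\le x}\frac{\mu_f(n)}n\Big(1-\frac nx\Big)+O(1).
\]
The sum on the right is a polynomial of norm $O(x^3)$. Its expectation is $O(1)$, since only cubes $n$ contribute. By \eqref{model0} and \eqref{omega}, it follows that $\sum_f\omega_f^2\ll1/q$. Hence
\[
1\ll\Big(\sum_{f\in\F^+}\omega_f\Big)^2\le|\F^+|\sum_{f\in\F}\omega_f^2\ll\frac{|\F^+|}q,
\]
which proves Theorem \ref{thm3}. \qed

\begin{thebibliography}{99}
\small
\bibitem{Bl} V. Blomer, \emph{On the central value of symmetric square $L$-functions}, Math. Z. 260 (2008).
\bibitem{BM} V. Blomer and D. Mili\'cevi\'c, \emph{Kloosterman sums in residue classes}, J. Eur. Math. Soc. 17 (2015).
\bibitem{Ch} V. Chandee, \emph{Explicit upper bounds for $L$-functions on the critical line}, Proc. Amer. Math. Soc. 137 (2009).
\bibitem{CM} J. Cogdell and P. Michel, \emph{On the complex moments of symmetric power $L$-functions at $s=1$}, Int. Math. Res. Not. (2004).
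\bibitem{CFKRS} J. B. Conrey, D. W. Farmer, J. P. Keating, M. O. Rubinstein and N. C. Snaith, \emph{Integral moments of $L$-functions}, Proc. London Math. Soc. 91 (2005).
\bibitem{CF} B. Conrey and A. Fazzari, \emph{Averages of long Dirichlet polynomials with modular coefficients}, arXiv preprint (2022).
\bibitem{DFL} C. David, A. Florea and M. Lal\'in, \emph{Non-vanishing for cubic $L$-functions}, Forum Math. Sigma 9 (2021).
\bibitem{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and Fourier coefficients of cusp forms}, Invent. Math. 70 (1982).
\bibitem{Dr} S. Drappeau, \emph{Sums of Kloosterman sums in arithmetic progressions, and the error term in the dispersion method}, Proc. London Math. Soc. 114 (2017).
\bibitem{Ha} A. J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.
\bibitem{HeS} W. Heap and K. Soundararajan, \emph{Lower bounds for moments of zeta and $L$-functions revisited}, Mathematika 68 (2022).
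\bibitem{HJL} J. Hoffstein, J. Jung and M. Lee, \emph{Non-vanishing of symmetric cube $L$-functions}, J. London Math. Soc. 107 (2023).
\bibitem{HL} J. Hoffstein and P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, with an appendix by D. Goldfeld, J. Hoffstein and D. Lieman, Ann. of Math. 140 (1994).
\bibitem{HS} B. Huang and A. S\"odergren, \emph{The first moment of symmetric cube $L$-functions}, arXiv:2611.32350.
\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{IM} H. Iwaniec and P. Michel, \emph{The second moment of the symmetric square $L$-functions}, Ann. Acad. Sci. Fenn. Math. 26 (2001).
\bibitem{KeS} J. P. Keating and N. C. Snaith, \emph{Random matrix theory and $L$-functions at $s=1/2$}, Comm. Math. Phys. 214 (2000).
\bibitem{Khan} R. Khan, \emph{Non-vanishing of the symmetric square $L$-function at the central point}, Proc. London Math. Soc. 100 (2010).
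\bibitem{Kim} H. Kim, \emph{Functoriality for the exterior square of $GL_4$ and the symmetric fourth of $GL_2$}, with appendices by D. Ramakrishnan and by H. Kim and P. Sarnak, J. Amer. Math. Soc. 16 (2003).
\bibitem{KiS} H. Kim and F. Shahidi, \emph{Cuspidality of symmetric powers with applications}, Duke Math. J. 112 (2002).
\bibitem{LR} S. Lester and M. Radziwi\l\l, \emph{Signs of Fourier coefficients of half-integral weight modular forms}, Math. Ann. 379 (2021).
\bibitem{Liu} Z. Liu, \emph{Mixed moment of symmetric square and adjoint square $L$-functions in the level aspect}, arXiv:2612.01943.
\bibitem{So} K. Soundararajan, \emph{Extreme values of zeta and $L$-functions}, Math. Ann. 342 (2008).
\bibitem{To} B. Topacogullari, \emph{On a certain additive divisor problem}, Acta Arith. 181 (2017); numbering as in arXiv:1512.05770.
\end{thebibliography}

\end{document}
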